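\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}

\DeclareMathOperator{\asdim}{asdim}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\hd}{hd}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\gen}[1]{\langle #1\rangle}

\title{A Higman embedding theorem preserving asymptotic dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Higman proved that every finitely generated recursively presented group $G$ embeds in a finitely presented group $H$. We prove that $H$ can be chosen so that $G$ is undistorted in $H$ and $\asdim H\le\max(\asdim G,3)$. The same group $H$ satisfies the corresponding bound for cohomological and homological dimension over every commutative ring. As a consequence, for every $n\ge3$, the finitely generated subgroups of finitely presented groups of dimension at most $n$ are exactly the finitely generated recursively presented groups of dimension at most $n$. We also obtain a finitely presented group of asymptotic dimension two and infinite Assouad--Nagata dimension.
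\end{abstract}

\maketitle

\section{Introduction}

Higman's embedding theorem \cite{Higman} says that a finitely generated group is a subgroup of a finitely presented group if and only if it is recursively presented. By a theorem of Olshanskii \cite{Olshanskii} the embedding can be made undistorted, that is, bi-Lipschitz for the word metrics. Bartholdi and Mikhailov \cite{BM} recently showed that the larger group can be taken of type $F_k$ for any given $k$. These statements put no bound on the dimension of the larger group. The last step of Higman's proof, the ``rope trick'' (see \cite{LS,FZ}), can be combined with standard permanence results to keep the dimension finite. However, it places the given group in a direct product with another infinite group, and the resulting bound loses an additive constant. Sapir \cite{Sapir} avoided this loss for groups with a recursive aspherical presentation, which he embedded in groups with a finite aspherical presentation. His theorem concerns geometric dimension two and does not bound the asymptotic dimension.

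In this paper we show that no dimension needs to be lost from dimension three on, either for asymptotic or for cohomological dimension. For asymptotic dimension the analogous statement is false in dimension one. We do not settle dimension two. Our main technical result is that a recursively presented group of dimension $n\ge2$ embeds in a group of the same dimension in which all but finitely many defining relations lie in finitely many subgroups of dimension at most two.

The Introduction continues with the facts on dimension that we use (\ref{ss-dim}) and the construction of this intermediate group (\ref{ss-G}). The embedding theorem (Theorem \ref{t-main}) and the resulting characterization of subgroups (Corollary \ref{c-char}) come next. Section \ref{s-lamp} treats lamplighter groups, for which a simpler construction reaches dimension two. The two propositions behind the theorem are proved in Sections \ref{s-benign} and \ref{s-proof}. Section \ref{s-EM} relates the theorem to two conjectures of Engel and Marcinkowski.

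\subsection{Dimension of groups acting on trees}\label{ss-dim}
All groups are countable, and $g^h=h^{-1}gh$.

An $r$-\emph{chain} in a metric space is a finite sequence of points in which consecutive points are at distance at most $r$. A set is $r$-\emph{connected} if any two of its points are joined by an $r$-chain inside it. A colouring is $(r,D)$-\emph{good} if every monochromatic $r$-connected set has diameter at most $D$. A space has asymptotic dimension at most $d$ if for every $r$ it has, for some $D$, an $(r,D)$-good colouring with $d+1$ colours. A group is given any proper left-invariant metric. Its asymptotic dimension is the supremum of those of its finitely generated subgroups, and is subadditive in group extensions \cite{DS,BD}. A finitely generated group has Assouad--Nagata dimension at most $d$ if, for a word metric, $D$ can be taken linear in $r$.

We write $\dim$ for any one of $\asdim$, $\cd_R$ and $\hd_R$, where $R$ is a nonzero commutative ring. In each case $\dim$ does not increase on passing to subgroups, a free group has $\dim\le1$, and a product of two free groups has $\dim\le2$.

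\begin{lemma}\label{l-tree}
Let $d\ge1$ and let $\Gamma$ act on a tree without inversions. If all vertex stabilizers have $\dim\le d$ and all edge stabilizers have $\dim\le d-1$, then $\dim\Gamma\le d$.
\end{lemma}

For $\cd_R$ and $\hd_R$ this follows from the exactness of the augmented chain complex of the tree. For $\asdim$ it is due to Dranishnikov \cite{Dranishnikov} and Tselekidis \cite{Tselekidis} in the case of amalgams and HNN extensions of finitely generated groups. We need infinitely generated stabilizers, so we give a proof in Appendix \ref{app}.

We also use the following standard fact.

\begin{lemma}\label{l-britton}
Let $A$ be the HNN extension of a group $B$ along isomorphisms $\theta_e\colon M_e\to M'_e$. Let $D\le B$ satisfy $\theta_e(D\cap M_e)=D\cap M'_e$ for all $e$. Then $D$ and the stable letters generate the HNN extension of $D$ along the restrictions of the $\theta_e$.
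\end{lemma}

Indeed, a reduced word of the smaller extension is reduced in $A$, and Britton's lemma \cite[IV.2]{LS} applies.

\subsection{The intermediate group}\label{ss-G}
Let $G$ be recursively presented, with a finite generating set $Y\neq\emptyset$ such that
\begin{equation}\label{e-star}
\text{each $y\in Y$ has infinite order, and $\gen y\cap\gen{y'}=1$ for $y\ne y'$.}
\end{equation}
Let $F$ be the free group on $Y$, and let $\bar w$ be the image in $G$ of $w\in F$.

Take a letter $u$ and letters $s_g$, $g\in G$. Let $S$ be the free group on the $s_g$, and put
\[
B=G*\gen u*S,\qquad t_g=s_g^{-1}gu,\qquad T=\gen{t_g: g\in G}.
\]
The map fixing $G$ and $u$ and sending $s_g$ to $t_g$ is an automorphism of $B$. Hence $T$ is free on the $t_g$ and $B=G*\gen u*T$. For $g\in G$ let $\alpha_g$ be the automorphism of $B$ given by
\[
\alpha_g|_G=\mathrm{id},\qquad \alpha_g(u)=gu,\qquad \alpha_g(s_h)=s_{hg}.
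\]
It satisfies $\alpha_g(t_h)=t_{hg}$. We use it only on the free subgroups of rank four
\[
M_y=\gen{y,u,s_1,s_y}=\gen{y,u,t_1,t_y},\qquad y\in Y.
\]
Form the HNN extension
\begin{equation}\label{e-A}
A=\bigl\langle B,\ c_{y,w}\ (y\in Y,\ w\in F)\ \big|\ m^{c_{y,w}}=\alpha_{\bar w}(m)\ \ (m\in M_y)\bigr\rangle,
\end{equation}
and let $C\le A$ be the free group on the stable letters.

Let $\Phi$ be the free group on letters $a_y,b_y,c_y$, $y\in Y$. Write $w(a)$ and $w(b)$ for the copies of $w\in F$ in the letters $a_y$ and $b_y$. We embed $C$ in $\Phi$ by
\[
c_{y,w}=w(b)^{-1}\,c_y\,w(a).
\]
This map is injective, because no letter $c_y$ cancels in the image of a reduced word in the $c_{y,w}$. The intermediate group is
\[
G'=A*_C\Phi .
\]
It contains $G$. All edge groups used to build $B$, $A$ and $G'$ are free, so Lemma \ref{l-tree} gives
\begin{equation}\label{e-dimG}
\dim G'\le\max(\dim G,2).
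\end{equation}

Let $\Delta$ be the graph with vertex set $G$ which has, for each pair $(y,w)$, two oriented edges labelled $c_{y,w}$: one from $1$ to $\bar w$ and one from $y$ to $y\bar w$. It is connected. The label of a path is an element of $C$, and the labels of the closed paths at $1$ form a subgroup $Z\le C$. Put
\[
s=s_1,\quad t=t_1,\quad \Pi=\{s,t\}\cup Y,\qquad
Z_s=Z_t=Z,\quad Z_y=\gen{c_{y,w}:w\in F}.
\]
Each $Z_p$, $p\in\Pi$, is a recursively enumerable subgroup of $\Phi$. This is clear for $Z_y$. A word in the $c_{y,w}$ labels a closed path at $1$ if and only if, for some choice of one of the two edges for each of its letters, the endpoints match. This amounts to finitely many equations in $G$, and the true equations can be enumerated.

\subsection{The embedding theorem}\label{ss-thm}

\begin{thm}\label{t-main}
Every finitely generated recursively presented group $G$ is an undistorted subgroup of a finitely presented group $H$ such that
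\[
\asdim H\le\max(\asdim G,3)
\]
and, for every nonzero commutative ring $R$,
\[
\cd_RH\le\max(\cd_RG,3),\qquad \hd_RH\le\max(\hd_RG,3).
\]
\end{thm}

The proof rests on a second description of $G'$.

\begin{proposition}\label{p-main}
Let $G'$ be as in \ref{ss-G}.
\begin{enumerate}
\item The group $G'$ is generated by $\Phi$ and $\Pi$, with defining relations
\begin{align}
[p,\varphi]&=1 &&(p\in\Pi,\ \varphi\in Z_p),\label{e-inf}\\
(st)^{c_{y,y}}&=y\,st &&(y\in Y).\label{e-fin}
\end{align}
\item For each $p\in\Pi$, the natural homomorphism from
\[
\Gamma_p=\gen{\Phi,\,p\mid [p,\varphi]=1\ \ (\varphi\in Z_p)}
\]
to $G'$ is injective.
\end{enumerate}
\end{proposition}

We also need Higman's theorem that recursively enumerable subgroups of free groups are benign, in the following form.

\begin{proposition}\label{p-benign}
Let $\Phi$ be a free group of finite rank and $Z\le\Phi$ a recursively enumerable subgroup. Let $Q$ be a finitely presented group, and let $\rho,\rho'\colon\Phi\to Q$ be homomorphisms that agree on $Z$. Then there are a product $K$ of two free groups of finite rank, an embedding $\Phi\le K$ and a finitely generated subgroup $P\le K$ such that
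\begin{enumerate}
\item $\Phi\cap P=Z$;
\item $\rho$ and $\rho'$ extend to homomorphisms $K\to Q$ that agree on $P$.
\end{enumerate}
\end{proposition}

Proposition \ref{p-benign} is proved in Section \ref{s-benign} and Proposition \ref{p-main} in Section \ref{s-proof}. We now deduce the theorem from them.

\begin{proof}[Proof of Theorem \ref{t-main}]
Let $g_1,\dots,g_m$ be distinct nontrivial generators of $G$. The set $\{z,g_1z,\dots,g_mz\}$ generates $G*\gen z$ and satisfies \eqref{e-star}. The group $G*\gen z$ is recursively presented, retracts onto $G$, and has dimension at most $\max(\dim G,1)$. So we may assume that \eqref{e-star} holds for $G$ itself.

By \cite{Olshanskii}, $G$ is an undistorted subgroup of some finitely presented group $Q$. The dimension of $Q$ plays no role. Define $\rho\colon\Phi\to Q$ by $\rho(a_y)=y$ and $\rho(b_y)=\rho(c_y)=1$, so that $\rho(c_{y,w})=\bar w$. A path in $\Delta$ that starts at $h$ and has label $\varphi$ ends at $h\rho(\varphi)$. Hence $\rho$ is trivial on $Z$.

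Apply Proposition \ref{p-benign} to each $Z_p$, taking $\rho'$ trivial for $p=s,t$ and $\rho'=\rho$ for $p\in Y$. We obtain groups $P_p\le K_p$ and extensions $\rho_p,\rho'_p\colon K_p\to Q$. The group
\[
\widehat\Gamma_p=\gen{K_p,\,p\mid [p,k]=1\ \ (k\in P_p)}
\]
is finitely presented, and it contains $\Gamma_p$ by Lemma \ref{l-britton}. Lemma \ref{l-tree} gives $\dim\Gamma_p\le2$ and $\dim\widehat\Gamma_p\le3$.

By part (2) of Proposition \ref{p-main} we can form the star-shaped tree of groups with $G'$ at the centre, the $\widehat\Gamma_p$ at the leaves and the $\Gamma_p$ on the edges. Let $H$ be its fundamental group. It contains $G$, and by \eqref{e-dimG} and Lemma \ref{l-tree},
\[
\dim H\le\max(\dim G,3).
\]
Present $G'$ as in part (1) of Proposition \ref{p-main}. The relations \eqref{e-inf} already hold in the groups $\widehat\Gamma_p$. So $H$ is obtained from the free product of the $\widehat\Gamma_p$ by identifying their copies of $\Phi$ and imposing \eqref{e-fin}. This is a finite presentation.

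To bound the distortion, we let $H$ act on $\ZZ\times Q$ from the right. Put
\[
(j,q)\,s=(-j,q),\qquad (j,q)\,t=(1-j,q).
\]
The other generators fix $j$ and multiply $q$ on the right by the following elements:
\[
\begin{array}{c|ccc}
 & j\le-1 & j=0 & j\ge1\\ \hline
y\in Y & 1 & y & 1\\
k\in K_s & \rho'_s(k) & 1 & \rho_s(k)\\
k\in K_t & \rho'_t(k) & \rho'_t(k) & \rho_t(k)\\
k\in K_y & 1 & 1 & \rho_y(k)
\end{array}
\]
We check the relations. Every copy of $\varphi\in\Phi$ multiplies by $\rho(\varphi)$ when $j\ge1$ and acts trivially otherwise. Since $\rho_p=\rho'_p$ on $P_p$, the group $P_s$ commutes with $s$ and $P_t$ commutes with $t$. The group $K_y$ commutes with $y$ because their supports are disjoint. Finally, $st$ is the shift $j\mapsto j+1$ and $\rho(c_{y,y})=y$. So both sides of \eqref{e-fin} send $(0,q)$ to $(1,qy)$, and $(j,q)$ to $(j+1,q)$ for $j\neq0$.

There is a constant $L$ such that each generator of $H$, and its inverse, multiplies the second coordinate of any point by an element of length at most $L$ in $Q$. For $g\in G$ we have $(0,1)g=(0,g)$, and therefore $|g|_Q\le L|g|_H$. Since $G$ is undistorted in $Q$, it is undistorted in $H$.
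\end{proof}

\noindent{\bf Remark.} The element $u=st$ commutes with $Z$, and this fact together with the relations for $p\in Y$ and \eqref{e-fin} already forces all relations of $G$. But $\gen{\Phi,u}$ contains $G$, so it cannot serve as a two-dimensional edge group. This is the reason for splitting $u$ into the factors $s$ and $t$.

\medskip

\noindent{\bf Remark.} The group $H$ is built from $G$, free groups and products of two free groups by amalgams, HNN extensions and an increasing union. So every finite subgroup of $H$ is conjugate into $G$. These operations preserve exactness, coarse embeddability in Hilbert space and finite decomposition complexity \cite{DG,Guentner}, so $H$ has each of these properties whenever $G$ does.

\subsection{Subgroups of finitely presented groups of given dimension}\label{ss-cor}
Finitely generated subgroups of finitely presented groups are recursively presented, and $\dim$ is monotone. The theorem therefore gives a characterization.

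\begin{corollary}\label{c-char}
Let $n\ge3$, and let $\dim$ be one of $\asdim$, $\cd_R$, $\hd_R$. A finitely generated group embeds in a finitely presented group with $\dim\le n$ if and only if it is recursively presented and has $\dim\le n$.
\end{corollary}

For $\asdim$ and $n=1$ this fails. The group $(\ZZ/2)\wr\ZZ$ has asymptotic dimension one, whereas finitely presented groups of asymptotic dimension one are virtually free \cite{FW,Gentimis}. We do not know whether the corollary holds for $n=2$.

\section{Special case: Lamplighter groups}\label{s-lamp}
For lamplighter groups over free groups, a different and shorter argument lowers the bound from three to two. Nothing in the proof of Theorem \ref{t-main} depends on this section. The argument combines the Rips construction \cite{Rips} with a version of Baumslag's device \cite{Baumslag} for deriving infinitely many commutation relations from one.

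\begin{proposition}\label{p-lamp}
Let $\Phi$ be a free group of finite rank and $Z\le\Phi$ a recursively enumerable subgroup. Then $\mathbb F_2[Z\backslash\Phi]\rtimes\Phi$ embeds in a finitely presented group of asymptotic dimension at most two.
\end{proposition}

\begin{proof}
Take $P\le K$ from Proposition \ref{p-benign}, with $Q$ trivial, and let $V=\mathbb F_2[P\backslash K]$. Let $\Theta$ be the finitely presented group obtained from $K\times K$ by adding two generators $\sigma,\tau$ that commute with the diagonal subgroup. It acts on $V\oplus V$: the group $K\times K$ acts factorwise, $\sigma$ exchanges the summands, and $\tau$ sends $(v,v')$ to $(v+v',v')$.

By \cite{Rips} there is a finitely presented $C'(1/6)$ group $\Sigma$ and a surjection $\Sigma\to\Theta$ with finitely generated kernel $N$. Finitely generated $C'(1/6)$ groups have asymptotic dimension at most two \cite{Sledd}. Since $V$ is locally finite, the same holds for $E=(V\oplus V)\rtimes\Sigma$. The diagonal embedding of the free group $\Phi$ in $\Theta$ lifts to $\Sigma$, and $\Phi\cap P=Z$. So $E$ contains the given group.

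It remains to present $E$. Add to $\Sigma$ two generators $v_1,v_2$ that commute with $N$. As $N$ is normal, $\Sigma$ then acts through $\Theta$ on the subgroup $U$ generated by the $\Sigma$-conjugates of $v_1$ and $v_2$. Require further that $P\times K$ fix $v_1$, that $K\times P$ fix $v_2$, and that
\[
v_1^2=v_2^2=[v_1,v_2]=1,\quad v_1^\tau=v_1,\quad v_2^\tau=v_1v_2,\quad v_1^\sigma=v_2,\quad v_2^\sigma=v_1.
\]
These are finitely many relations. They hold in $E$ if $v_i$ is the coset $P$ in the $i$-th summand.

Put $v_i(k)=v_i^{(k,k)}$, which depends only on $Pk$. Conjugating $[v_1,v_2]=1$ by $(k,l)$ shows that $v_1(k)$ commutes with $v_2(l)$. Conjugating this relation by $\tau$ shows that $v_1(k)$ commutes with $v_1(l)v_2(l)$, and hence with $v_1(l)$. Applying $\sigma$, we see that $v_2(k)$ commutes with $v_2(l)$. The $v_i(k)$ thus generate a $\Theta$-invariant elementary abelian group, which must be $U$. Their images form a basis of $V\oplus V$, so $U=V\oplus V$ and we have presented $E$.
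\end{proof}

Finitely generated groups of finite asymptotic dimension and infinite Assouad--Nagata dimension were found by Nowak \cite{Nowak}; see also \cite{BDL}. A counting argument in the spirit of \cite{Nowak} gives a finitely presented example of the least possible asymptotic dimension.

\begin{corollary}
There is a finitely presented group of asymptotic dimension two and infinite Assouad--Nagata dimension.
\end{corollary}

\begin{proof}
Take the group $E$ above with $\Phi$ of rank two and $Z=1$. It is not virtually free, so $\asdim E=2$. For some $c>0$ and all large $r$ it contains $m\ge e^{cr}$ independent commuting involutions of length at most $r/2$. They span a cube $I=(\ZZ/2)^m$.

Consider an $(r,D)$-good colouring of $E$ with $d+1$ colours. The $m$ neighbours in $I$ of a point $x\in I$ are at mutual distance at most $r$. So at least $m/(d+1)$ of them lie in one maximal monochromatic $r$-connected subset $J(x)$ of $I$. For each such maximal subset $J$ let $J^+=J\cup\{x:J(x)=J\}$. Then $\sum_J|J^+|\le2^{m+1}$, while the numbers of edges of the cube spanned by the sets $J^+$ add up to at least $2^mm/(2d+2)$.

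A set of $\nu$ vertices of a cube spans at most $\frac12\nu\log_2\nu$ edges \cite{Hart}. Hence some $J^+$ has at least $2^{m/(2d+2)}$ points. Its diameter is at most $D+r$, and balls in $E$ grow at most exponentially. So, for fixed $d$, the number $D+r$ is at least a constant multiple of $e^{cr}$, and $D$ is not linear in $r$.
\end{proof}

\section{Recursively enumerable subgroups of free groups}\label{s-benign}
Here we prove Proposition \ref{p-benign}. We use the statement of Higman's embedding theorem and Mihailova's fibre product \cite{Mihailova}.

\begin{proof}[Proof of Proposition \ref{p-benign}]
The double $\Phi*_Z\Phi$ is finitely generated and recursively presented, so it embeds in a finitely presented group $\Lambda$. Let $\iota,\iota'\colon\Phi\to\Lambda$ be the embeddings of its two factors. Then $\iota(\varphi)=\iota'(\varphi)$ if and only if $\varphi\in Z$.

Choose a finite presentation of $\Lambda\times Q$, with free group $F_1$, relators $r_1,\dots,r_m$ and quotient map $\pi\colon F_1\to\Lambda\times Q$. Put
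\[
K=F_1\times F_1,\qquad P=\{(v,v')\in K:\pi(v)=\pi(v')\}.
\]
The group $P$ is generated by the diagonal subgroup and the elements $(r_i,1)$, so it is finitely generated.

Since $\Phi$ is free, the homomorphisms $(\iota,\rho)$ and $(\iota',\rho')$ from $\Phi$ to $\Lambda\times Q$ lift to homomorphisms $\lambda,\lambda'\colon\Phi\to F_1$. The map $(\lambda,\lambda')\colon\Phi\to K$ is injective because $\iota$ is. It sends $\varphi$ into $P$ exactly when $\iota(\varphi)=\iota'(\varphi)$ and $\rho(\varphi)=\rho'(\varphi)$, that is, exactly when $\varphi\in Z$. This proves (1). For (2), compose the two projections $K\to F_1$ with $\pi$ and with the projection to $Q$.
\end{proof}

\section{The defining relations of the intermediate group}\label{s-proof}
We now prove Proposition \ref{p-main}, with the notation of \ref{ss-G}. If $\Delta$ has an edge from $h$ to $h'$ labelled $c$, then $s_h^c=s_{h'}$ and $t_h^c=t_{h'}$ by \eqref{e-A}. Consequently
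\begin{equation}\label{e-path}
s^\varphi=s_g,\qquad t^\varphi=t_g
\end{equation}
in $G'$ whenever $\varphi$ is the label of a path from $1$ to $g$.

\subsection{Proof of part (1) of Proposition \ref{p-main}}
Let $\tilde G$ be the group generated by $\Phi$ and symbols $p\in\Pi$, subject to \eqref{e-inf} and \eqref{e-fin}. These relations hold in $G'$. For $p=s,t$ this is \eqref{e-path}. For $p=y$ it is the equation $\alpha_{\bar w}(y)=y$. Relation \eqref{e-fin} is the equation $\alpha_y(u)=yu$, since $st=u$. We get a homomorphism $\tilde G\to G'$. It is surjective, since its image contains $\Phi$, $Y$, $u$ and, by \eqref{e-path}, every $s_g$. We construct a left inverse.

For $g\in G$ choose a path in $\Delta$ from $1$ to $g$, with label $\varphi$, and define elements of $\tilde G$ by
\[
\tilde s_g=s^\varphi,\qquad \tilde t_g=t^\varphi,\qquad x_g=\tilde s_g\tilde t_g=(st)^\varphi .
\]
They do not depend on the path, because $Z$ commutes with $s$ and $t$. Adding one edge to a path gives
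\begin{equation}\label{e-edge}
\tilde s_h^{\,c_{y,w}}=\tilde s_{h\bar w},\qquad x_h^{c_{y,w}}=x_{h\bar w}\qquad\text{for }h\in\{1,y\}.
\end{equation}
In particular, \eqref{e-fin} reads $x_y=yx_1$. We conjugate this equation by $c_{y,w}$, which commutes with $y$ by \eqref{e-inf}. By \eqref{e-edge} the result is $x_{y\bar w}=yx_{\bar w}$. Thus $x_{y^{\pm1}g}=y^{\pm1}x_g$ for all $g\in G$. Induction on the length of $w$ now gives
\begin{equation}\label{e-x}
x_{\bar w}=w\,x_1\qquad(w\in F),
\end{equation}
where the word $w$ on the right is evaluated in $\tilde G$.

If $\bar w=1$, then \eqref{e-x} shows that $w=1$ in $\tilde G$. So $y\mapsto y$ defines a homomorphism $G\to\tilde G$. Extend it to $B$ by $u\mapsto x_1$ and $s_g\mapsto\tilde s_g$. By \eqref{e-x} it sends $gu$ to $x_g$, and hence $t_g$ to $\tilde t_g$.

The relations in \eqref{e-A} need only be checked for $m=y,u,s_1,s_y$. For $m=y$ they hold in $\tilde G$ by \eqref{e-inf}, and for the other three elements by \eqref{e-edge}. So the homomorphism extends to $A$, and then, by the natural map on $\Phi$, to $G'$. The composite $\tilde G\to G'\to\tilde G$ fixes $\Phi$ and $\Pi$, and is therefore the identity.\qed

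\subsection{Proof of part (2) of Proposition \ref{p-main}}
Put $D_s=S$, $D_t=T$ and $D_y=\gen y$ for $y\in Y$. Each $\alpha_g$ is an automorphism of $B$ that maps $D_p$ onto itself. Hence
\[
\alpha_g(D_p\cap M_y)=D_p\cap\alpha_g(M_y).
\]
By Lemma \ref{l-britton}, the subgroup $A_p=\gen{D_p,C}$ of $A$ is the HNN extension of $D_p$ along the restrictions of the $\alpha_{\bar w}$ to $D_p\cap M_y$.

In each of the decompositions $B=G*\gen u*S=G*\gen u*T$, the group $M_y$ is generated by subgroups of the free factors. Normal forms in free products therefore give
\[
M_y\cap S=\gen{s_1,s_y},\qquad M_y\cap T=\gen{t_1,t_y},\qquad M_y\cap G=\gen y .
\]

It follows that $A_s$ is generated by $C$ and the $s_g$, with one defining relation $s_h^c=s_{h'}$ for each edge of $\Delta$ from $h$ to $h'$ with label $c$. Since $\Delta$ is connected, we can use \eqref{e-path} to eliminate all $s_g$ with $g\ne1$. The remaining relations say that $s$ commutes with the labels of closed paths at $1$. The same holds for $t$. If $p\in Y$, then by \eqref{e-star} the group $D_p$ is infinite cyclic, and $D_p\cap M_y$ equals $D_p$ for $y=p$ and is trivial otherwise. In every case we find
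\[
A_p=\gen{C,\,p\mid[p,\varphi]=1\ \ (\varphi\in Z_p)}.
\]
Finally $C\le A_p\le A$. By the normal form theorem for amalgams, the subgroup of $G'=A*_C\Phi$ generated by $A_p$ and $\Phi$ is $A_p*_C\Phi=\Gamma_p$.\qed

\section{Relation to the Engel--Marcinkowski conjectures}\label{s-EM}
In their work on the periodic cyclic homology of group rings, Engel and Marcinkowski \cite{EM} proposed two statements about a group $G$ of finite asymptotic dimension:
\begin{enumerate}
\item[(A)] $\hd_{\mathbb Q}G$ is finite.
\item[(B)] For every $g\in G$ of infinite order, with centralizer $C_G(g)$, the group $C_G(g)/\gen g$ has finite asymptotic dimension.
\end{enumerate}
Together they imply the Burghelea conjecture for $G$. We do not decide these statements here. Our theorem shows that assuming a finite presentation is of no more help with them than assuming a recursive one.

\begin{corollary}
If a finitely generated recursively presented group $G$ of finite asymptotic dimension $n$ violates {\rm(A)} or {\rm(B)}, then so does a finitely presented group of asymptotic dimension at most $\max(n,3)$.
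\end{corollary}

Indeed, for the group $H$ of Theorem \ref{t-main} we have $\hd_{\mathbb Q}G\le\hd_{\mathbb Q}H$, and $C_G(g)/\gen g$ is a subgroup of $C_H(g)/\gen g$.

\appendix

\section{Colourings and actions on trees}\label{app}
We prove Lemma \ref{l-tree} for asymptotic dimension. The strategy, which is to cut along a sparse set of edges, is that of \cite{Dranishnikov}.

We may assume that $\Gamma$ is finitely generated. Call the tree $\mathcal T$. By subdividing a Cayley graph we obtain a connected locally finite graph $X$, on which $\Gamma$ acts freely and cocompactly, and an equivariant map $f\colon X\to\mathcal T$ that sends edges to edges or vertices. We must colour the vertex set of $X$, with the path metric.

The vertices over a vertex $v$ of $\mathcal T$ form finitely many orbits of the stabilizer of $v$, so they form a set of asymptotic dimension at most $d$. Likewise, the endpoints of the edges mapped onto an edge $e$ form a set of asymptotic dimension at most $d-1$. The graph $f(X)$ has finitely many orbits of vertices and edges, so all bounds below are uniform in $v$ and $e$.

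\subsection*{Preimages of balls}
For $v\in f(X)$ let $X_k$ be the preimage of the ball of radius $k$ about $v$. We show that $\asdim X_k\le d$ by induction on $k$, the case $k=0$ being known.

Given $r$, let $N$ be the set of points of $X_k$ within distance $r$ of $X_{k-1}$. A path between the fibres over two different vertices at distance $k$ from $v$ meets $X_{k-1}$. So every $r$-connected subset of $X_k\setminus N$ lies in one fibre, and $X_k\setminus N$ has an $(r,D)$-good colouring with $d+1$ colours, for some $D$. By induction, $N$ has a $(D+2r,D')$-good colouring with the same colours, for some $D'$. In a monochromatic $r$-chain, the points that belong to $N$ form a $(D+2r)$-chain. So the combined colouring is $(r,D'+2D+2r)$-good.

\subsection*{Walls and pieces}
Fix an integer $r\ge1$. Put $\ell=(2d+2)r$ and $k=\ell+r+1$. Choose a root $o\in f(X)$, and call distance from $o$ in $\mathcal T$ height. Let $\mathcal E$ be the set of edges of $\mathcal T$ whose higher endpoint has height divisible by $k$. For $e\in\mathcal E$ let $\mathcal T_e$ be the component of $\mathcal T\setminus e$ not containing $o$, and put
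\[
\delta_e(x)=\operatorname{dist}\bigl(x,\,X\setminus f^{-1}(\mathcal T_e)\bigr),\qquad
W_e=\{x: r<\delta_e(x)\le\ell\}.
\]
The wall $W_e$ lies within distance $\ell$ of the edges mapped onto $e$, so $\asdim W_e\le d-1$. Distinct walls are more than $r$ apart. For edges at the same height this holds because $\delta_e>r$ on $W_e$. For edges at different heights it holds because $k>\ell+r$.

A point outside $W_e$ has either $\delta_e\le r$ or $\delta_e>\ell$. We call these the two sides of $W_e$. Since $\delta_e$ is $1$-Lipschitz, an $r$-connected set that misses $W_e$ lies on one side of it. Divide the complement of the walls into \emph{pieces}, two points being in the same piece if they are on the same side of every wall.

The image of a piece in $\mathcal T$ has diameter less than $2(k+r)$. Otherwise it contains points $x,x'$ such that the geodesic from $f(x)$ to $f(x')$ ends with $k+r$ edges leading away from $o$. One of the first $k$ of these, say $e$, lies in $\mathcal E$. Then $\delta_e(x)=0$ and $\delta_e(x')>r$, a contradiction. By the previous step, the pieces have asymptotic dimension at most $d$, uniformly.

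\subsection*{The colouring}
Give the walls $(r,D)$-good colourings with the colours $1,\dots,d$. For each $i$, change to $0$ the colour of those points of $W_e$ that have colour $i$ and satisfy
\[
2ir<\delta_e\le(2i+1)r .
\]
The layers for different $i$ are more than $r$ apart, so the new colouring is still $(r,D)$-good.

Let $\Xi$ be a monochromatic $r$-connected subset of $W_e$. If it has colour $0$, it lies in one layer. If it has colour $i\ge1$, it cannot cross the $i$-th layer. In both cases, either $\delta_e\le\ell-r$ on all of $\Xi$, or $\delta_e>2r$ on all of $\Xi$. Hence the points outside the walls that are within distance $r$ of $\Xi$ all lie on one side of $W_e$. Together with $\Xi$ they form an $r$-connected set that misses every other wall. So they lie in a single piece.

Now give the pieces $(D+2r,D')$-good colourings with the colours $0,\dots,d$. In a monochromatic $r$-chain of $X$, the points outside the walls form a $(D+2r)$-chain in a single piece. The resulting colouring of $X$ is therefore $(r,D'+2D+2r)$-good, and $\asdim\Gamma\le d$.\qed

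\end{document}
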